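\documentclass{amsart}
\usepackage{amssymb,stmaryrd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Poly}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Set}{\mathcal{S}}
\newcommand{\Near}{\mathcal{N}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Jump}[1]{\llbracket #1\rrbracket}
\newcommand{\Avg}[1]{\{\!\!\{#1\}\!\!\}}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\DivG}{div_{dG}}
\DeclareMathOperator{\Curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\best}{best}
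\DeclareMathOperator{\Ex}{Ex}

\begin{document}

\title[Instance optimality of the maximum strategy]{Instance optimal and
pressure robust adaptive discretizations of the Stokes equations by the
maximum marking strategy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the classical maximum marking strategy is instance optimal.
For the Stokes equations in two and three dimensions, we combine it with a
quasi-optimal and pressure robust discontinuous Galerkin discretization of
arbitrary order. After any number of steps, the velocity error is bounded by
the best total velocity error among all bisection meshes of proportional
size, irrespective of the pressure and the viscosity. Every marking parameter
and every penalty above the coercivity threshold is admissible, and one
bisection per marked simplex suffices. Instance optimality holds also for
Lagrange elements and the Poisson problem in any dimension. The proof
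replaces energy reduction by a square summable majorant of the nearly maximal
error indicators, which is valid on all meshes at once.
\end{abstract}

\maketitle

\section{Introduction}

The programme pursued in \cite{KVZ,KZ,VZ} has produced discretizations of the
Stokes equations
\begin{equation}\label{Stokes}
-\mu\Delta u+\nabla p=f\quad\text{and}\quad\Div u=0\quad\text{in }\Omega,
\qquad u=0\quad\text{on }\partial\Omega
\end{equation}
that make nearly the best use of a given mesh. This paper is about the choice
of the mesh.

To describe the problem, let $u_\M$ be the discontinuous Galerkin (dG)
velocity of Kreuzer, Verf\"urth and Zanotti \cite{KVZ} on a mesh $\M$. It is
\emph{quasi-optimal and pressure robust}, that is
\begin{equation}\label{qopr}
\en{u-u_\M}\le C\inf_w\|\nabla_\M(u-w)\|,
\end{equation}
where $\en{\cdot}$ is the dG norm and $w$ varies among the piecewise
polynomials of the given degree. In practice, meshes $\M_0,\M_1,\dots$ are
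generated by computing error indicators $\xi_\M(K)$ and bisecting some marked
simplices. A classical rule \cite{BR,BV} is the \emph{maximum strategy}, which
marks $K\in\M$ when
\begin{equation}\label{max}
\xi_\M(K)\ge\theta\,t_\M,\qquad t_\M:=\max_{K'\in\M}\xi_\M(K').
\end{equation}
Let $\Err(\M)$ be the best error in \eqref{qopr}, augmented by an oscillation
that depends only on $u$. Following \cite{DKS}, we call the adaptive loop
\emph{instance optimal and pressure robust} when there are $c,C>0$,
independent of $f$, $\mu$ and $k$, such that
\begin{equation}\label{io}
\en{u-u_{\M_k}}+\Err(\M_k)\le C\min\bigl\{\Err(\M)\mid
\#\M-\#\M_0\le c\,(\#\M_k-\#\M_0)\bigr\}.
\end{equation}
Here $\M$ varies among all conforming bisection refinements of $\M_0$. This
estimate implies optimal convergence rates, but it is stronger, since it
compares the loop with the best meshes at every single step.

Theorem~\ref{T:main} below establishes \eqref{io}
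\begin{itemize}
\item in two and three dimensions, for every degree and every
$\theta\in(0,1]$,
\item for every penalty parameter above the coercivity threshold,
\item with one bisection per marked simplex, no coarsening and no separate
marking of the data.
\end{itemize}
Theorem~\ref{T:Poisson} gives the corresponding result for the Poisson
problem with Lagrange elements in any dimension. To our knowledge, the latter
is new even for linear elements in the plane.

Plain convergence of the maximum strategy is proved in \cite{MSV} for
conforming methods and in \cite{KG} for dG methods with any coercive penalty.
Diening, Kreuzer and Stevenson \cite{DKS} proved instance optimality for the
Poisson problem in two dimensions, after modifying \eqref{max} so as to
accumulate the indicators along the conforming closure. That result was
extended, with the same restrictions, to Crouzeix--Raviart elements for the
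Poisson and Stokes problems \cite{KS} and to higher degrees \cite{IP}. For the
unmodified rule, Li \cite{Li} recently obtained optimal algebraic rates for
the Poisson problem in any dimension. Most other optimality results concern
rates for D\"orfler marking, see \cite{CFPP,DS,Fei,Ste07} and, for dG methods
with a sufficiently large penalty, \cite{BN}.

The difficulty with \eqref{max} is the following. D\"orfler marking treats a
fixed portion of the estimator in each step, so that perturbations which are
small compared to the global error can be tolerated. The maximum strategy may
instead take arbitrarily many steps, each treating a tiny portion. Hence every
marked indicator must be accounted for individually. In \cite{DKS} this is
done by the decrease of the energy. Here the bilinear form and the discrete
load change with the mesh and no such decrease is available. We show instead
that
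\[
\xi_\M(K)\le S(K)+\varepsilon\,t_\M,
\]
where $\varepsilon>0$ is arbitrary and $S$ is a square summable function on
the set of all simplices, which \emph{does not depend on $\M$}. The proof is an
excess decay argument in the style of elliptic regularity theory, cf.\
\cite{GM}. It exploits that, on any shape regular mesh, discrete solutions
behave like exact ones as long as their excess is much larger than $t_\M$.

In section~\ref{S:loop} we introduce the adaptive loop and reduce \eqref{io}
to the existence of $S$. In section~\ref{S:majorant} we construct $S$ and
state the main results.

\section{Adaptive discontinuous Galerkin discretization of the Stokes
equations}\label{S:loop}

\subsection{Stokes equations}

Let $\Omega\subseteq\R^d$, $d\in\{2,3\}$, be a bounded, connected, open
polyhedron whose boundary is locally a Lipschitz graph. Functions on $\Omega$
are extended by zero. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar
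product and the norm of $L^2$, and $\|\cdot\|_U$ for the norm of $L^2(U)$. For
$\mu>0$ and $f\in H^{-1}(\Omega)^d$, the velocity in \eqref{Stokes} is the
element of $Z:=\{z\in H^1_0(\Omega)^d\mid\Div z=0\}$ such that
$\mu(\nabla u,\nabla z)=\langle f,z\rangle$ for all $z\in Z$. In order to have
explicit indicators, we assume
\begin{equation}\label{load}
g:=\mu^{-1}\Curl f\in L^2(\Omega).
\end{equation}
This puts no restriction on the pressure, and $g=-\Curl\Delta u$ is determined
by the velocity. For $d=2$, the $\Curl$ of a vector field, the cross product
and the potentials $\psi$ below are scalars, as usual.

We write $A\lesssim B$ for $A\le CB$. Unless indicated otherwise, constants
depend only on $\Omega$ and on the initial mesh, the degree and the penalty
parameter introduced below. For a cube $Q$, we denote by $r_Q$ its side length
and by $\lambda Q$ the concentric cube with side length $\lambda r_Q$. All
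cubes are open.

We need two classical tools. First, if $\varphi\in L^2(\Omega)$ has zero mean
and vanishes outside a cube $Q$, there is $b\in H^1_0(\Omega)^d$ with
\begin{equation}\label{Bog}
\Div b=\varphi,\qquad\operatorname{supp}b\subseteq CQ,\qquad
\|\nabla b\|\lesssim\|\varphi\|.
\end{equation}
Indeed, one applies the Bogovski\u{\i} operator \cite[section~III.3]{Galdi} on
$Q$ if $Q\subseteq\Omega$, on the part of $\Omega$ in a coordinate cylinder of
size $Cr_Q$ if $Q$ is small and meets $\partial\Omega$, and on $\Omega$
otherwise. Second, Dorronsoro's inequality \cite{Dor} states that
\begin{equation}\label{Dor}
\sum_{Q\text{ dyadic}}r_Q^{-2}\inf_{q\in\Poly_1}\|v-q\|_{4Q}^2
\lesssim\|\nabla v\|^2\qquad\forall v\in H^1(\R^d).
\end{equation}
It follows from Plancherel's theorem, since the cubes with side $r$ contribute
at most $C\int\min\{r^2|k|^4,r^{-2}\}|\hat v(k)|^2\,dk$. By extension,
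\eqref{Dor} localizes to cubes and simplices.

\subsection{Meshes and polynomials}\label{SS:meshes}

Let $\M_0$ be a face-to-face simplicial mesh of $\Omega$, labelled for newest
vertex bisection so that the matching condition of \cite{Ste08} holds. Let
$\MM$ be the family of its conforming refinements and let $\K$ consist of the
closed simplices of $\M_0$ and all their descendants. We set $h_K:=|K|^{1/d}$.
The set $\B(\M)\subseteq\K$ collects the simplices that are bisected to obtain
$\M$, hence $\#\B(\M)=\#\M-\#\M_0$. If $\M_{j+1}$ is the coarsest conforming
refinement of $\M_j$ in which the simplices of $\mathcal R_j\subseteq\M_j$ are
bisected, then \cite{BDD,Ste08}
\begin{equation}\label{closure}
\#\M_k-\#\M_0\lesssim\sum_{j<k}\#\mathcal R_j.
\end{equation}

Up to similarity, only finitely many simplices, pairs of simplices sharing a
face, and vertex stars occur. Each star is star-shaped with respect to a ball.
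(At a boundary vertex, move the center slightly in the direction of the local
Lipschitz graph.) Moreover,
\begin{equation}\label{grading}
h_{K'}\lesssim h_K+\dist(K,K')\qquad\forall K,K'\in\M.
\end{equation}
This is clear for touching simplices. Otherwise, the sum of the hat functions
of the vertices of $K'$ equals one on $K'$, vanishes on $K$ and has Lipschitz
constant $\lesssim h_{K'}^{-1}$.

The patch $\omega_K$ consists of $K\in\M$ and two layers of touching
simplices. We use the same symbol for its union. For a nonnegative function
$\varphi$ of simplices and a set $\Set$ of simplices, we abbreviate
$\varphi(\Set):=(\sum_{K\in\Set}\varphi(K)^2)^{1/2}$.

Fix $\ell\ge1$. Let $V_\M$ be the space of vector fields that are piecewise in
$\Poly_\ell^d$. We denote by $\pi_K$ the $L^2(K)$-projection onto
$\Poly_\ell$ and by $\Pi$ the simplex-wise $L^2$-projection onto
$\Poly_{\ell-1}$. For $K\in\K$, we set
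\[
\best_K(v):=\inf_{q\in\Poly_\ell^d}\|\nabla(v-q)\|_K,\quad
\osc(K):=h_K^2\|g-\Pi g\|_K,\quad
\Err(K)^2:=\best_K(u)^2+\osc(K)^2.
\]
This defines the total best error $\Err(\M)$ in \eqref{io}. Non-overlapping
descendants $K'$ of $K$ satisfy $\sum\Err(K')^2\le\Err(K)^2$. Hence $\Err$
does not increase under refinement and
\begin{equation}\label{subadd}
\Err(\M\setminus\B(\M'))\le\Err(\M')\qquad\forall\M,\M'\in\MM.
\end{equation}

\subsection{Discontinuous Galerkin discretization}

Let $\Sigma$ be the skeleton of $\M\in\MM$. On a face, $h$ is the diameter,
$n$ a unit normal, and $\Jump{\cdot}$ and $\Avg{\cdot}$ are the jump and the
average. On $\partial\Omega$, both are the trace and $n$ points outwards. With
the broken gradient $\nabla_\M$, we set
\begin{gather*}
a(w,v):=(\nabla_\M w,\nabla_\M v)-\int_\Sigma\bigl(\Avg{\nabla w}n\cdot\Jump v
+\Jump w\cdot\Avg{\nabla v}n\bigr)+\int_\Sigma\frac\eta h\Jump w\cdot\Jump v,\\
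\en{v}_U^2:=\|\nabla_\M v\|_{U\cap\Omega}^2
+\int_{U\cap\Sigma}\frac\eta h|\Jump v|^2,\qquad\en v:=\en v_{\R^d}.
\end{gather*}
Let $\overline\eta$ be such that
$\int_\Sigma h|\Avg\tau|^2\le\overline\eta\|\tau\|^2$ for all $\M\in\MM$ and
all piecewise polynomial matrix fields $\tau$ of degree $\ell-1$. We only
assume $\eta>\overline\eta$, so that $a$ is coercive on $V_\M$. The discrete
divergence is the piecewise polynomial of degree $\ell-1$ with
\[
(\DivG v,q)=(\Div_\M v,q)-\int_\Sigma\Jump v\cdot n\,\Avg q
\]
for all such polynomials $q$. It has zero mean. We denote its kernel in $V_\M$
by $Z_\M$.

The load is discretized by the linear operator $E:V_\M\to H_0^1(\Omega)^d$ of
\cite[section~3]{KVZ}, see section~3.7 there for $d=3$. Any operator with the
following properties will do.
\begin{itemize}
\item[(E1)] $Ev$ has the same moments as $\Avg v$ up to degree $\ell-1$ on
interior faces, and the same moments as $v$ up to degree $\ell-2$ in
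simplices.
\item[(E2)] $\Div Ev=\DivG v$.
\item[(E3)] On $K\in\M$, the field $Ev$ is a piecewise polynomial of bounded
degree on the split of $K$ at its barycenter, and
$\|v-Ev\|_K\lesssim\sum_{F\cap K\ne\emptyset}\|h^{1/2}\Jump v\|_F$, the sum
being over faces.
\end{itemize}
Since $E$ maps $Z_\M$ into $Z$, the discrete velocity $u_\M\in Z_\M$ is
characterized by
\begin{equation}\label{dG}
a(u_\M,v)=\mu^{-1}\langle f,Ev\rangle=(\nabla u,\nabla Ev)
\qquad\forall v\in Z_\M.
\end{equation}

Set $Gv:=\Pi\nabla Ev$, $Nv:=\nabla Ev-Gv$ and $Lv:=\nabla_\M v-Gv$. By (E1)
and integration by parts, $(Lv,\tau)=\int_\Sigma\Jump v\cdot\Avg\tau n$ for
all $\tau$ as above. Therefore
\begin{equation}\label{split}
a(w,v)=(Gw,Gv)+J(w,v),\qquad
J(w,v):=\int_\Sigma\frac\eta h\Jump w\cdot\Jump v-(Lw,Lv),
\end{equation}
and $J(v,v)\ge(\eta-\overline\eta)\|h^{-1/2}\Jump v\|_\Sigma^2$. Note that
$\|Lv\|_K$ and $\|Nv\|_K$ are bounded by the norm of $h^{-1/2}\Jump v$ on the
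faces of $K$ and on the faces touching $K$, respectively.

We also use the Brezzi--Douglas--Marini interpolant
$I:H^1_0(\Omega)^d\to V_\M$, see \cite{BBF}. It acts simplex by simplex,
reproduces $\Poly_\ell^d$, preserves the fluxes through the faces and
satisfies $\DivG Iv=\Pi\Div v$ and $\en{Iv}\lesssim\|\nabla v\|$. Let
$\Gamma_K\supseteq\partial K$ be the union of the faces of the split in (E3)
and set $\|v\|_{*,K}^2:=h_K^{-2}\|v\|_K^2+h_K^{-1}\|v\|_{\Gamma_K}^2$. As $I$
is defined by moments on $K$ and on its faces, we have
\begin{equation}\label{interp}
\|v-Iv\|_{*,K}\lesssim\|v-\pi_Kv\|_{*,K}\lesssim\best_K(v),\qquad
\|\nabla(v-Iv)\|_K\lesssim\best_K(v).
\end{equation}
By (E3) and $\Jump{Iv}=\Jump{Iv-v}$, the same bounds hold for $v-EIv$, with
the right-hand sides summed over the simplices touching $K$.

\subsection{Error indicators}

For $v\in V_\M$, $\tilde g\in L^2(\Omega)$ and $K\in\M$, define
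\begin{align*}
\xi(v,\tilde g;K)^2:={}&h_K^4\|\tilde g+\Curl\Delta v\|_K^2
+h_K^3\|\Jump{\Delta v}\times n\|_{\partial K\cap\Omega}^2\\
&+h_K\|\Jump{\nabla v}n\|_{\partial K\cap\Omega}^2
+h_K^{-1}\|\Jump v\|_{\partial K}^2.
\end{align*}
This is a seminorm of the pair $(v,\tilde g)$. The indicators are
$\xi_\M(K):=\xi(u_\M,g;K)$. Taking the $\Curl$ of the residual to eliminate
the pressure is an idea from \cite{LMS}, see also \cite{DWZ} for pressure
robust estimators for dG methods.

\begin{lemma}[Residual bound]\label{L:residual}
Let $(\tilde u,\tilde g)$ be $(u,g)$ or $(0,0)$. For $v\in V_\M$ and $z\in Z$,
\[
|(\nabla\tilde u-Gv,\nabla(z-EIz))|
\lesssim\sum_{K\in\M}\xi(v,\tilde g;\omega_K)\best_K(z).
\]
\end{lemma}

\begin{proof}
The field $y:=z-EIz\in Z$ has zero flux through all faces, by (E1). For a
vertex $x$ with hat function $\lambda_x$, star $\omega_x$ and local mesh size
$h_x$, set
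\[
y_x':=\lambda_xy-\sum_{F\ni x}\Bigl(\int_F\lambda_xy\cdot n\Bigr)b_Fn,
\]
where $F$ is an interior face and $b_F$ its bubble, scaled so that
$\int_Fb_F=1$. Then $\sum_xy_x'=y$, and $\Div y_x'$ has zero mean on each
simplex. Let $y_x:=y_x'-\sum_KB_K\Div y_x'$, with the Bogovski\u{\i} operator
$B_K$ of $K$. By linearity $\sum_xy_x=y$. Moreover, $y_x\in H^1_0(\omega_x)^d$
is divergence-free and
$\|\nabla y_x\|\lesssim\|\nabla y\|_{\omega_x}+h_x^{-1}\|y\|_{\omega_x}$.

On a domain that is star-shaped with respect to a ball, $\Curl$ has a bounded
right inverse from the divergence-free fields in $H^1_0$ to $H_0^2$, see
\cite{CM}. Thus $y_x=\Curl\psi_x$ with $\psi_x\in H_0^2(\omega_x)$ and
$\|D^2\psi_x\|\lesssim\|\nabla y_x\|$, and
\[
(\nabla\tilde u-Gv,\nabla y_x)
=(\tilde g,\psi_x)-(\nabla_\M v,\nabla\Curl\psi_x)+(Lv,\nabla y_x).
\]
We integrate the second term by parts twice on each simplex. The scaled
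Friedrichs and trace inequalities bound the result by
$C\xi(v,\tilde g;\omega_x)\|\nabla y_x\|$. Summing over $x$ and using
\eqref{interp} for $y$ gives the claim.
\end{proof}

The discretization sees $u$ only through the weaker local errors
\[
s(K)^2:=\|u-\pi_Ku\|_{*,K}^2+\osc(K)^2,\qquad K\in\K.
\]
They can be summed over all generations.

\begin{lemma}[Summability]\label{L:sum}
For all $K\in\K$, we have
$\sum_{K'\in\K,\,K'\subseteq K}s(K')^2\lesssim\Err(K)^2$.
\end{lemma}

\begin{proof}
The oscillations of successive generations are bounded by a geometric
sequence. Set $\beta(K'):=h_{K'}^{-1}\|u-\pi_{K'}u\|_{K'}$. Applying
\eqref{Dor} to an extension of $(u-q)_{|K}$, with $q$ realizing $\best_K(u)$,
gives $\sum_{K'\subseteq K}\beta(K')^2\lesssim\best_K(u)^2$.

Next, fix $K'$ and let $\pi_i$ be the piecewise projection on the set $\K_i$
of its descendants after $i$ bisections. The one-sided traces of $\pi_iu$
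converge to $u$ in $L^2(\Gamma_{K'})$. An inverse estimate yields
$h_{K'}^{-1}\|(\pi_{i+1}-\pi_i)u\|_{\Gamma_{K'}}^2\lesssim
2^{-i/d}\beta(\K_i)^2$. By telescoping and the Cauchy--Schwarz inequality,
\[
h_{K'}^{-1}\|u-\pi_{K'}u\|_{\Gamma_{K'}}^2
\lesssim\sum_{K''\subseteq K'}(h_{K''}/h_{K'})^{1/2}\beta(K'')^2.
\]
We sum over $K'\subseteq K$ and exchange the two sums.
\end{proof}

For $v\in V_\M$ and $K\in\M$, we measure the deviation from affine fields by
\[
\zeta(v;K)^2:=\inf_{A\in\R^{d\times d}}\|\nabla_\M v-A\|_{\omega_K}^2
+\int_{\omega_K\cap\Sigma}\frac\eta h|\Jump v|^2.
\]
Inverse estimates imply
\begin{equation}\label{xi-zeta}
\xi(v,0;K)\lesssim\zeta(v;K)\le\en v_{\omega_K}.
\end{equation}

\begin{lemma}[Local sources of the error]\label{L:sources}
We have $\xi(Iu,g;K)\lesssim s(\omega_K)$ for all $K\in\M$. Moreover, there
are linear functionals $F_K$ such that $e:=u_\M-Iu\in Z_\M$ satisfies
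\begin{equation}\label{sources}
a(e,v)=\sum_{K\in\M}F_K(v),\qquad|F_K(v)|\lesssim s(\omega_K)\,\zeta(v;K)
\qquad\forall v\in Z_\M.
\end{equation}
\end{lemma}

\begin{proof}
Let $U$ be the interior of $K$, or of the union of $K$ and its neighbour
across a face $F$. Consider piecewise polynomials $v$ and $\bar g$ of degrees
$\ell$ and $\ell-1$ on $U$, with $\Div_\M v=0$. We claim that the terms of
$\xi(v,\bar g;K)$ on $K$ and $F$ are bounded by a multiple of
\begin{equation}\label{seminorm}
h_K^{-1/2}\|\Jump v\|_F+\sup_{\psi\in C_c^\infty(U)}
\frac{(\bar g,\psi)+(v,\Delta\Curl\psi)}{h_K\|D^3\psi\|},
\end{equation}
where $F$ is omitted in the first case. By scaling and finite dimension, it
suffices to check that they vanish when \eqref{seminorm} does. In that case
$v$ is continuous, and test functions supported in one simplex give
$\bar g+\Curl\Delta v=0$ there. Test functions vanishing on $F$ show that the
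tangential part of $\Jump{\nabla v}n$ vanishes. Its normal part equals
$\Jump{\Div v}=0$. General test functions then give
$\Jump{\Delta v}\times n=0$.

For $v=Iu$ and $\bar g=\Pi g$, the numerator in \eqref{seminorm} is
$(\Pi g-g,\psi)+(Iu-u,\Delta\Curl\psi)$. Hence \eqref{interp} proves the first
statement.

For the second one, set $y:=u-EIu$. From \eqref{dG} and \eqref{split} we get
\[
a(e,v)=(\nabla y,\nabla Ev)+(NIu,Nv)-J(Iu,v).
\]
We integrate the first term by parts on the split simplices. This pairs $y$
with the piecewise Laplacian of $Ev$ and with the interior jumps of
$\nabla Ev$. Both are unchanged if a constant is subtracted from $\nabla Ev$.
Let $F_K$ collect all integrals on $K$, sharing common faces equally. Inverse
estimates, (E3) and \eqref{interp} give the asserted bound.
\end{proof}

The next result shows that the maximal indicator is large whenever the best
error is concentrated on few simplices.

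\begin{proposition}[Error bounds]\label{P:bounds}
We have $\en{u-u_\M}+\xi_\M(\M)\lesssim\Err(\M)$. Moreover, there is a
constant $C_*\ge1$ such that, for every finite set $\Set\subseteq\K$,
\begin{equation}\label{concentration}
\Err(\M)\le C_*\bigl(t_\M\sqrt{\#\Set}+\Err(\M\setminus\Set)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Testing \eqref{sources} with $e$ gives
$\en e\lesssim s(\M)\lesssim\Err(\M)$. The first claim follows from
\eqref{interp}, \eqref{xi-zeta} and Lemma~\ref{L:sources}.

Next, let $\sigma:=\nabla u-Gu_\M=\nabla(u-EIu)-\nabla Ee+Nu_\M$. By
\eqref{dG} and \eqref{split}, we have $(\sigma,\nabla Ee)=J(u_\M,e)$. Thus
\[
\|\sigma\|^2+J(u_\M,u_\M)=(\sigma,\nabla(u-EIu))+J(u_\M,Iu)
+(\nabla u-\Pi\nabla u,Nu_\M).
\]
The left-hand side controls $\en{u-u_\M}^2\ge\sum_K\best_K(u)^2$. We bound the
right-hand side by Lemma~\ref{L:residual} and \eqref{interp}. Since also
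$\osc(K)^2\le\Err(K)\xi_\M(K)$, we obtain
\[
\Err(\M)^2\lesssim\sum_{K\in\M}\Err(K)\,\xi_\M(\omega_K)
\lesssim\Err(\M)\,t_\M\sqrt{\#\Set}+\Err(\M\setminus\Set)\,\xi_\M(\M).
\]
The first claim now yields \eqref{concentration}.
\end{proof}

\subsection{Instance optimality}\label{SS:loop}

Fix $\theta\in(0,1]$. For $j=0,1,\dots$, the adaptive loop performs the
following steps.
\begin{itemize}
\item Solve \eqref{dG} on $\M_j$ and compute the indicators and their maximum
$t_j:=t_{\M_j}$.
\item Choose any nonempty set $\mathcal R_j\subseteq\M_j$ of simplices
satisfying \eqref{max}. If $t_j=0$, take $\mathcal R_j=\emptyset$ instead.
\item Let $\M_{j+1}$ be the coarsest conforming refinement of $\M_j$ in which
the simplices of $\mathcal R_j$ are bisected.
\end{itemize}
The classical strategy marks all simplices satisfying \eqref{max}. We shall
derive \eqref{io} from the following condition.
\begin{itemize}
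\item[(M)] For every $\varepsilon>0$ there is a constant $C_\varepsilon$,
independent of $f$ and $\mu$, with this property. For every $\M_*\in\MM$ there
is $S:\K\to[0,\infty)$ such that
\[
S(\K)\le C_\varepsilon\Err(\M_*)\qquad\text{and}\qquad
\xi_\M(K)\le S(K)+\varepsilon t_\M
\]
for all refinements $\M\in\MM$ of $\M_*$ and all $K\in\M$.
\end{itemize}

\begin{theorem}[Instance optimality by a majorant]\label{T:conditional}
If \textup{(M)} holds, then $\Err(\M_k)\to0$ and \eqref{io} holds for all $k$.
Only the constant $c$ depends on $\theta$.
\end{theorem}

\begin{proof}
Write $\Err_j:=\Err(\M_j)$. Apply (M) with $\varepsilon=\theta/2$ and
$\M_*=\M_k$. For $j\ge k$ and $K\in\mathcal R_j$, we get
$\theta t_j/2\le S(K)$. No simplex is marked twice, hence
\begin{equation}\label{budget}
\sum_{j\ge k}t_j^2\,\#\mathcal R_j\le C_\theta\,\Err_k^2\qquad\forall k\ge0.
\end{equation}
In particular, $t_j\to0$. For any $\M\in\MM$, \eqref{concentration} with
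$\Set=\B(\M)$ and \eqref{subadd} give $\limsup\Err_j\le C_*\Err(\M)$.
Therefore $\Err_j\to0$.

Now fix $k$ with $\Err_k>0$ and let $\M\in\MM$ satisfy
$\Err(\M)\le\Err_k/(4C_*)$. Let $j_i$ be the first index with
$\Err_{j_i}\le2^{-i}\Err_0$ and let $n$ be the least integer with
$2^{1-n}\le1/(4C_*)$. Define
\[
\Set_i:=\bigl(\B(\M)\cap\B(\M_{j_{i+n}})\bigr)\setminus\B(\M_{j_i}).
\]
Each simplex belongs to at most $n$ of these sets, so
$\sum_i\#\Set_i\le n\,\#\B(\M)$.

Let $j_i\le j<j_{i+1}$ and $j<k$, whence $\Err_j>2^{-i-1}\Err_0$. A simplex of
$\M_j\setminus\Set_i$ lies outside $\B(\M)$ or outside $\B(\M_{j_{i+n}})$. By
\eqref{subadd},
\[
\Err(\M_j\setminus\Set_i)\le\Err(\M)+\Err_{j_{i+n}}\le\Err_j/(2C_*).
\]
Thus \eqref{concentration} gives $4^{-i}\Err_0^2\le16C_*^2\,t_j^2\,\#\Set_i$.
We multiply by $\#\mathcal R_j$, sum over these $j$ and use \eqref{budget}
starting from $j_i$. This shows that at most $16C_*^2C_\theta\,\#\Set_i$
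simplices are marked in these steps. Summing over $i$ and using
\eqref{closure}, we arrive at
\[
\#\M_k-\#\M_0\le C_\theta'\,(\#\M-\#\M_0).
\]
Take $c:=1/(2C_\theta')$. If $\M_k\ne\M_0$, no such $\M$ competes in
\eqref{io}. If $\M_k=\M_0$, the only competitor is $\M_0$. Hence
$\Err_k\le4C_*\Err(\M)$ for all competitors, which is also true when
$\Err_k=0$. We conclude by Proposition~\ref{P:bounds}.
\end{proof}

\begin{remark}[Comparison of meshes]
Comparing $\M_j$ with the bisections common to two more accurate meshes is
related to the lower diamond estimate of \cite{DKS}. Here it reduces to
\eqref{subadd}, because best errors are localized to simplices, as in
\cite{Vee}.
\end{remark}

\section{A mesh-independent majorant of the indicators}\label{S:majorant}

\subsection{Outline of the construction}

We follow the error from the scale of $\Omega$ down to the scale of a simplex,
along a chain of dyadic cubes. In each cube, we split it into the parts
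generated by near and by far sources $F_K$.
\begin{itemize}
\item The far part solves the homogeneous discrete equations. Its excess
decays geometrically along the chain, possibly at a slow rate
(Lemma~\ref{L:decay}). This does not suffice, because the subcubes on which it
concentrates depend on the mesh.
\item For exact solutions, the worst decay factors of all subcubes are square
summable (Lemma~\ref{L:envelope}).
\item The far part inherits these factors, up to an error controlled by the
largest indicator (Lemma~\ref{L:step}).
\item The near part enters only through sources whose size is close to the one
of the cube, up to geometrically decaying weights (Lemma~\ref{L:far}).
\end{itemize}
We use the summable factors on all but the last few scales. This leaves an
error $Ct_\M$, which the slow decay on the last scales reduces to
$\varepsilon t_\M$.

\subsection{Preliminary observations}

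Let $\D$ be the set of dyadic cubes meeting $\Omega$. For $Q\in\D$, let
$\D_n(Q)$ collect its subcubes in $\D$ with side $2^{-n}r_Q$. We say that $Q$
is \emph{resolved} by $\M$ if it meets some $K\in\M$ with $h_K\le r_Q$.
Ancestors of resolved cubes are resolved.

For each $K\in\K$, we fix a cube $Q_K\in\D$ meeting $K$, with
$h_K\le r_{Q_K}\lesssim h_K$, so large that $\omega_K\subseteq3Q_K$ in every
mesh containing $K$. It is resolved by these meshes. Each cube is assigned to
a bounded number of simplices of $\K$.

In Lemmas~\ref{L:Cacc}, \ref{L:decay} and \ref{L:step} we enlarge a resolved
cube $Q$ a fixed number of times, by dilating it or by adding the simplices
$K$ that meet it, their patches or their cubes $Q_K$. By \eqref{grading}, the
outcome lies in $CQ$. We fix $m_0$ so large that $r_{CQ}\le r_{\widehat Q}/2$,
and hence $CQ\subseteq2\widehat Q$, where $\widehat Q$ is the ancestor of $Q$
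with side $2^{m_0}r_Q$.

Let $\Aff_Q$ be the space of divergence-free affine fields if
$3Q\subseteq\Omega$, and $\Aff_Q:=\{0\}$ otherwise. We define the excess and
its weak counterpart by
\[
\Ex(v,Q):=\inf_{q\in\Aff_Q}\en{v-q}_{3Q},\qquad
\Phi(v,Q):=r_Q^{-1}\inf_{q\in\Aff_Q}\|v-q\|_{3Q}.
\]
If $3Q'\subseteq3Q$, then $\Aff_Q\subseteq\Aff_{Q'}$ and
$\Ex(v,Q')\le\Ex(v,Q)$. Moreover,
\begin{equation}\label{zeta-Ex}
\zeta(v;K)\le\Ex(v,Q_K)\qquad\forall v\in V_\M,\ K\in\M.
\end{equation}

We call $w\in Z_\M$ a \emph{discrete solution} in an open set $U$ if
$a(w,v)=0$ for all $v\in Z_\M$ with support in $U$. We call $w\in Z$ an
\emph{exact solution} in $U$ if $(\nabla w,\nabla z)=0$ for all $z\in Z$ with
support in $U$. For exact solutions, all cubes count as resolved and $Ew:=w$.

\subsection{Decay of the excess}

We begin with a Caccioppoli inequality, cf.\ \cite{GM} for the Stokes
equations and \cite{DGS} for scalar problems on shape regular meshes.

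\begin{lemma}[Caccioppoli inequality]\label{L:Cacc}
Let $Q$ be resolved and let $w$ be a discrete or an exact solution in
$3\widehat Q$. Then
\[
\Ex(w,Q)^2\lesssim\Phi(w,\widehat Q)^2+\Phi(w,\widehat Q)\Ex(w,\widehat Q).
\]
\end{lemma}

\begin{proof}
Let $w$ be a discrete solution. Choose $q\in\Aff_{\widehat Q}$ realizing
$\Phi:=\Phi(w,\widehat Q)$ and set $\bar w:=w-q$. Integration by parts gives
$a(q',v)=0$ for all $q'\in\Aff_{\widehat Q}$ and all $v\in V_\M$ with support
in $2\widehat Q$. Also, $\DivG\bar w=0$ on the simplices in $2\widehat Q$.

Take a cut-off function $0\le\chi_0\le1$, supported in $CQ$, with
$|\nabla\chi_0|\le r_Q^{-1}$, that equals one on all simplices meeting $3Q$.
Let $\chi$ be piecewise constant, with $\chi_K$ the value of $\chi_0$ at the
barycenter of $K$. For neighbours,
$|\chi_K-\chi_{K'}|\lesssim h_K/r_Q$. The symmetry of $a$ and inverse
estimates give
\begin{equation}\label{IMS}
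a(\chi\bar w,\chi\bar w)-a(\bar w,\chi^2\bar w)
=-\tfrac12\sum_{K,K'}(\chi_K-\chi_{K'})^2\,a(1_K\bar w,1_{K'}\bar w)
\lesssim\Phi^2.
\end{equation}
On each $K$, the function $\varphi:=\DivG(\chi^2\bar w)$ equals
$\DivG((\chi^2-\chi_K^2)\bar w)$. Hence $\|\varphi\|\lesssim\Phi$. Let $b$ be
as in \eqref{Bog}. Then $\chi^2\bar w-Ib\in Z_\M$ is supported in
$2\widehat Q$ and, for all $q'\in\Aff_{\widehat Q}$,
\[
a(\bar w,\chi^2\bar w)=a(\bar w,Ib)=a(w-q',Ib)
\lesssim\en{w-q'}_{3\widehat Q}\,\Phi.
\]
The claim follows from
$\Ex(w,Q)^2\le\en{\chi\bar w}^2\lesssim a(\chi\bar w,\chi\bar w)$.

For an exact solution, take $\chi=\chi_0$ and omit $I$. The difference in
\eqref{IMS} is then $\|\bar w\otimes\nabla\chi\|^2$, and
$\varphi=2\chi\nabla\chi\cdot\bar w$.
\end{proof}

\begin{lemma}[Slow decay]\label{L:decay}
There is a constant $\delta>0$ such that every discrete or exact solution $w$
in $3Q$, $Q\in\D$, satisfies
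\[
\sum_{Q'}\Ex(w,Q')^2\lesssim2^{-2\delta n}\Ex(w,Q)^2\qquad\forall n\ge1,
\]
where $Q'$ varies among the resolved cubes in $2Q$ with side $2^{-n}r_Q$.
\end{lemma}

\begin{proof}
For $z\in Z$ and $R\in\D$, we have
\begin{equation}\label{Phi-beta}
\Phi(z,R)\lesssim r_R^{-1}\|z-q\|_{4R}\qquad\forall q\in\Poly_1^d.
\end{equation}
Indeed, if $3R\subseteq\Omega$, testing $\Div(z-q)$ with a bump function gives
$\|\Div q\|_{4R}\lesssim r_R^{-1}\|z-q\|_{4R}$, so we can remove the
divergence of $q$. Otherwise, $z$ vanishes on a ball in $4R$ with radius
comparable to $r_R$, and $\|q\|_{4R}\lesssim\|z-q\|_{4R}$.

Let $T_n$ and $W_n$ be the sums of $\Ex(w,R)^2$ and $\Phi(w,R)^2$,
respectively, over the resolved cubes $R\in\D_n(Q)$. We claim that
\begin{equation}\label{square}
\sum_{n\ge m_0}W_n\lesssim\Ex(w,Q)^2.
\end{equation}
Fix one of the boundedly many resolved cubes $P\in\D_{m_0}(Q)$ and
$q\in\Aff_Q$. For resolved $R\subseteq P$, we use
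$\Phi(w,R)\le\Phi(Ew,R)+r_R^{-1}\|w-Ew\|_{3R}$. By \eqref{Phi-beta},
\eqref{Dor} and (E3),
\[
\sum_R\Phi(Ew,R)^2\lesssim\|\nabla(Ew-q)\|_{4P}^2\lesssim\en{w-q}_{3Q}^2.
\]
A simplex $K$ meets $3R$ only if $h_K\lesssim r_R$, and then for boundedly
many $R$ of each size. Hence (E3) also gives
\[
\sum_Rr_R^{-2}\|w-Ew\|_{3R}^2
\lesssim\sum_{K\cap3P\ne\emptyset}h_K^{-2}\|w-Ew\|_K^2\lesssim\en{w-q}_{3Q}^2.
\]
This proves \eqref{square}.

Lemma~\ref{L:Cacc} and Young's inequality yield
$T_n\le\frac12T_{n-m_0}+CW_{n-m_0}$ for $n\ge2m_0$. For $n<2m_0$, we have
$T_n\lesssim\Ex(w,Q)^2$. Summing and using \eqref{square}, we find
$\sum_{n\ge1}T_n\lesssim\Ex(w,Q)^2$. The same estimate applies to all resolved
cubes in $\D_k(Q)$, so $\sum_{n>k}T_n\le CT_k$ for all $k$. Thus the tails of
the series decrease by the factor $C/(1+C)$ in each step. This is the claim
for subcubes of $Q$. Finally, we apply it to the cubes $P\subseteq2Q$ of $\D$
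with side $r_Q/2$, for which $3P\subseteq3Q$.
\end{proof}

\subsection{Comparison with exact solutions}

For $P\in\D$ and $Q'\in\D_n(P)$, let $\nu(P,Q')\le1$ be the best constant in
\[
\Ex(z,Q')\le\nu(P,Q')\Ex(z,P)
\qquad\text{for all exact solutions $z$ in $3P$}.
\]
The worst solution depends on $Q'$. Nevertheless, these constants are square
summable. The proof adapts the low-rank argument of \cite{BH}, based on
iterated Caccioppoli inequalities.

\begin{lemma}[Summable decay factors]\label{L:envelope}
For all $P\in\D$ and $n\ge0$, we have
$\sum_{Q'\in\D_n(P)}\nu(P,Q')^2\lesssim2^{-2\delta n}$.
\end{lemma}

\begin{proof}
Let $H(R)$ be the Hilbert space obtained from the exact solutions in $3R$ and
the seminorm $\Ex(\cdot,R)$, by quotient and completion. For $R'\subseteq R$,
restriction defines a contraction $H(R)\to H(R')$.

Given an exact solution $z$ in $3\widehat R$, choose
$q\in\Aff_{\widehat R}$ realizing $\Ex(z,\widehat R)$, linearly in $z$. Divide
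$3\widehat R$ into $k^d$ equal cubes. If $z-q$ has zero mean on each of them,
which amounts to $dk^d$ linear conditions, the Poincar\'e inequality gives
$\Phi(z,\widehat R)\lesssim k^{-1}\Ex(z,\widehat R)$. By Lemma~\ref{L:Cacc},
$\Ex(z,R)\lesssim k^{-1/2}\Ex(z,\widehat R)$. The min-max principle shows that
the $i$-th singular value of $H(\widehat R)\to H(R)$ is
$\lesssim i^{-1/(2d)}$.

Consequently, a product of $d+1$ such maps has singular values
$\lesssim i^{-(d+1)/(2d)}$ and a bounded Hilbert--Schmidt norm. Set
$m_1:=(d+1)m_0$ and let $(z_i)$ be an orthonormal basis of $H(P)$ consisting
of exact solutions. For $n>m_1$, Lemma~\ref{L:decay} gives
\[
\sum_{Q'}\nu(P,Q')^2\le\sum_i\sum_{Q'}\Ex(z_i,Q')^2
\lesssim2^{-2\delta n}\sum_{R\in\D_{m_1}(P)}\sum_i\Ex(z_i,R)^2
\lesssim2^{-2\delta n}.
\]
For $n\le m_1$, the claim follows from $\nu\le1$.
\end{proof}

\begin{lemma}[One step of decay]\label{L:step}
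There are constants $m\in\mathbb N$ and $\rho>0$, and a function
$\kappa:\D\to[0,\frac12]$, all independent of $\M$, with
\begin{equation}\label{kappa}
\sum_{Q'\in\D_m(Q)}\kappa(Q')^2\le\tfrac14\qquad\forall Q\in\D,
\end{equation}
such that every discrete solution $w$ in $3Q$ and every resolved
$Q'\in\D_m(Q)$ satisfy
\begin{align}
\Ex(w,Q')&\le\tfrac12\Ex(w,Q),\label{slow}\\
\Ex(w,Q')&\le\kappa(Q')\Ex(w,Q)
+C\max\{\xi(w,0;K)\mid K\in\M,\ K\subseteq2Q,\ h_K\ge\rho r_Q\}.\label{fast}
\end{align}
An empty maximum is zero.
\end{lemma}

\begin{proof}
Let $m>m_0$ and let $P\in\D_{m_0}(Q)$ contain $Q'$. Then $P$ is resolved.
Denote by $\Set$ the union of the patches $\omega_K$ with
$K\cap3P\ne\emptyset$ and set $\Xi:=\xi(w,0;\Set)$. If $z\in Z$ is supported
in $3P$, then $Iz\in Z_\M$ is supported in $2Q$. So $a(w,Iz)=0$ and, by
\eqref{split} and Lemma~\ref{L:residual},
\[
(\nabla Ew,\nabla z)=(Nw,\nabla z)+(Gw,\nabla(z-EIz))-J(w,Iz)
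\lesssim\Xi\,\|\nabla z\|.
\]
We subtract from $Ew$ its orthogonal projection in $Z$ onto the closure of
these fields $z$. The result is an exact solution $\tilde w$ in $3P$ with
$\en{w-\tilde w}_{3P}\lesssim\Xi$. Therefore
\[
\Ex(w,Q')\le\nu(P,Q')\Ex(\tilde w,P)+C\Xi\le\nu(P,Q')\Ex(w,Q)+2C\Xi.
\]

For $K\in\Set$, the cube $Q_K\subseteq2Q$ has side at most $r_Q/2$. By
\eqref{xi-zeta}, \eqref{zeta-Ex} and Lemma~\ref{L:decay}, the simplices with
$h_K<\rho r_Q$ contribute at most $C\rho^\delta\Ex(w,Q)$ to $\Xi$. There are
at most $C\rho^{-d}$ other simplices in $\Set$. This proves \eqref{fast} with
$\kappa(Q'):=\nu(P,Q')+C\rho^\delta$, where this last constant does not depend
on $m$ or $\rho$. By Lemma~\ref{L:envelope},
\[
\sum_{Q'\in\D_m(Q)}\kappa(Q')^2\le C\bigl(2^{-2\delta m}+2^{dm}\rho^{2\delta}\bigr).
\]
We obtain \eqref{kappa} by choosing first $m$ large and then $\rho$ small. For
$m$ large, Lemma~\ref{L:decay} also gives \eqref{slow}.
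\end{proof}

Decreasing $\rho$ if necessary, we assume $h_K\ge\rho\,r_{Q_K}$ for all
$K\in\K$.

\subsection{Construction of the majorant}

For $\Set\subseteq\M$, let $e_\Set\in Z_\M$ solve
\[
a(e_\Set,v)=\sum_{K\in\Set}F_K(v)\qquad\forall v\in Z_\M,
\]
with $F_K$ from Lemma~\ref{L:sources}. Thus
$u_\M=Iu+e_\Set+e_{\M\setminus\Set}$. By duality, the slow decay implies that
small sources have little effect at a distance.

\begin{lemma}[Small sources]\label{L:far}
Let $U\subseteq\R^d$ be open or closed and let $r>0$. If
$h_K+\dist(K,U)\ge r$ for all $K\in\Set$, then
\[
\en{e_\Set}_U^2\lesssim\sum_{K\in\Set}(h_K/r)^\delta s(\omega_K)^2.
\]
\end{lemma}

\begin{proof}
Let $\langle\cdot,\cdot\rangle_U$ be the bilinear form inducing
$\en\cdot_U$. Define $\phi\in Z_\M$ by $a(\phi,v)=\langle e_\Set,v\rangle_U$
for all $v\in Z_\M$. Then $\en\phi\lesssim\en{e_\Set}_U$, the field $\phi$ is
a discrete solution outside $\overline U$, and
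\[
\en{e_\Set}_U^2=a(e_\Set,\phi)\lesssim\sum_{K\in\Set}s(\omega_K)\zeta(\phi;K).
\]
By the Cauchy--Schwarz inequality, it suffices to show
$\sum_{K\in\Set}(r/h_K)^\delta\zeta(\phi;K)^2\lesssim\en\phi^2$.

Fix a small constant $c_0$. For the simplices with $h_K\ge c_0r$, the bound
follows from \eqref{xi-zeta}. Any other $K\in\Set$ has distance at least $r/2$
from $U$. Then $Q_K$ is a proper subcube of a cube $P\in\D$ with
$r/(16\sqrt d)<r_P\le r/(8\sqrt d)$, and $3P\cap\overline U=\emptyset$. By
\eqref{zeta-Ex} and Lemma~\ref{L:decay}, these simplices contribute at most
$C\sum_P\sum_{n\ge1}2^{\delta n}2^{-2\delta n}\en\phi_{3P}^2\lesssim\en\phi^2$.
\end{proof}

\begin{theorem}[Majorant of the indicators]\label{T:majorant}
Condition \textup{(M)} holds.
\end{theorem}

\begin{proof}
Fix $\varepsilon>0$ and $\M_*\in\MM$. Let $\M\in\MM$ be any refinement of
$\M_*$.

\emph{Near sources.} For a resolved cube $Q$, set
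\[
\Near(Q):=\{K\in\M\mid\omega_K\cap4Q\ne\emptyset\},\qquad
w_Q:=e_{\M\setminus\Near(Q)},\qquad X(Q):=\Ex(w_Q,Q).
\]
By \eqref{sources}, $w_Q$ is a discrete solution in $3Q$. By \eqref{grading},
there is a constant $\Lambda$ such that $\omega_K\subseteq\Lambda Q$ for all
$K\in\Near(Q)$. For every $Q\in\D$, define
\[
\bar s(Q)^2:=\sum_{K\in\K\setminus\B(\M_*),\ K\subseteq\Lambda Q}
(h_K/r_Q)^\delta s(K)^2.
\]
This quantity does not depend on $\M$. A simplex $K$ lies in $\Lambda Q$ only
if $h_K\lesssim r_Q$, and then for boundedly many $Q$ of each size. Hence
Lemma~\ref{L:sum} gives
\begin{equation}\label{sbar}
\|\bar s\|_{\ell^2(\D)}\lesssim s(\K\setminus\B(\M_*))\lesssim\Err(\M_*).
\end{equation}

Let $K\in\Near(Q)$ with $h_K\ge\rho r_Q$. By \eqref{grading},
Lemma~\ref{L:far} applies with $\Set=\Near(Q)$, $U=\omega_K$ and $r$ a small
multiple of $h_K$. Thus $\xi(e_{\Near(Q)},0;K)\lesssim\bar s(Q)$. By
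Lemma~\ref{L:sources}, also $\xi(Iu,g;K)\lesssim\bar s(Q)$. Since
$u_\M=Iu+e_{\Near(Q)}+w_Q$, we infer
\begin{equation}\label{compare}
|\xi_\M(K)-\xi(w_Q,0;K)|\lesssim\bar s(Q).
\end{equation}

\emph{Recursion.} Let $Q'\in\D_m(Q)$ be resolved. Then
$w_{Q'}-w_Q=e_\Set$ with $\Set=\Near(Q)\setminus\Near(Q')$. These simplices
have distance at least $r_{Q'}/2$ from $3Q'$, so Lemma~\ref{L:far} yields
$\en{w_{Q'}-w_Q}_{3Q'}\lesssim\bar s(Q)$. We apply Lemma~\ref{L:step} to $w_Q$
and bound the maximum in \eqref{fast} by \eqref{compare}. For some constant
$C_1$, this gives
\begin{align}
X(Q')&\le\tfrac12X(Q)+C_1\bar s(Q),\label{rec-slow}\\
X(Q')&\le\kappa(Q')X(Q)+C_1\bar s(Q)+C_1t_\M.\label{rec-fast}
\end{align}

\emph{Summation.} Denote by $Q^+$ the ancestor of $Q$ with side $2^mr_Q$. By
\eqref{kappa}, the operator $y\mapsto(\kappa(Q)y(Q^+))_{Q\in\D}$ is positive
and has norm at most $\frac12$ on $\ell^2(\D)$. Hence the equation
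\[
Y(Q)=\kappa(Q)Y(Q^+)+C_1\bar s(Q^+),\qquad Q\in\D,
\]
has a nonnegative solution with
$\|Y\|_{\ell^2(\D)}\lesssim\|\bar s\|_{\ell^2(\D)}$. It does not depend on
$\M$. For $r_Q\ge\operatorname{diam}\Omega$, we have $\Near(Q)=\M$ and
$X(Q)=0$. Since $\kappa\le\frac12$, induction from large to small cubes in
\eqref{rec-fast} shows that
\begin{equation}\label{XY}
X(Q)\le Y(Q)+2C_1t_\M\qquad\text{for all resolved }Q.
\end{equation}

For $K\in\K$, set $Q_0:=Q_K$ and $Q_{i+1}:=Q_i^+$. If $K\in\M$, these cubes
are resolved, and \eqref{compare}, \eqref{xi-zeta} and \eqref{zeta-Ex} give
$\xi_\M(K)\le C_2(X(Q_0)+\bar s(Q_0))$. We use \eqref{rec-slow} $n$ times and
then \eqref{XY}, to obtain
\[
\xi_\M(K)\le S(K)+2^{1-n}C_1C_2\,t_\M,\qquad
S(K):=C_2\Bigl(Y(Q_n)+(1+C_1)\sum_{i=0}^n\bar s(Q_i)\Bigr).
\]
Choose $n$ with $2^{1-n}C_1C_2\le\varepsilon$. The function $S$ does not
depend on $\M$. Each of the maps $K\mapsto Q_i$, $i\le n$, takes any value at
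most $C2^{dmn}$ times on $\K$. Therefore \eqref{sbar} gives
$S(\K)\le C_\varepsilon\Err(\M_*)$.
\end{proof}

\subsection{Main results}

Theorems~\ref{T:conditional} and \ref{T:majorant} together prove the result
announced in the introduction.

\begin{theorem}[Instance optimality and pressure robustness]\label{T:main}
Let $d\in\{2,3\}$, $\ell\ge1$, $\eta>\overline\eta$ and $\theta\in(0,1]$.
There are constants $c,C>0$ with the following property. For every $\mu>0$ and
every $f\in H^{-1}(\Omega)^d$ with $\Curl f\in L^2(\Omega)$, the loop of
section~\ref{SS:loop} converges and
\[
\en{u-u_{\M_k}}+\osc(\M_k)\le
C\Bigl(\inf_{w\in V_\M}\|\nabla_\M(u-w)\|+\osc(\M)\Bigr)
\]
for all $k\ge0$ and all $\M\in\MM$ with
$\#\M-\#\M_0\le c\,(\#\M_k-\#\M_0)$. The constants depend only on $\Omega$,
$\M_0$, $\ell$, $\eta$ and, in the case of $c$, on $\theta$.
\end{theorem}

\begin{remark}[Pressure robustness and scope]
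Adding the gradient of any $L^2$-function to $f$ changes neither the discrete
velocities, nor the indicators, nor the above bound. Unlike \eqref{qopr}, the
theorem requires \eqref{load}, without which the indicators are not defined.
It bounds the number of simplices, and not the cumulative cost of solving
\eqref{dG}.
\end{remark}

\subsection{The Poisson problem in any dimension}

Finally, let $d\ge2$ and let $u\in H^1_0(\Omega)$ solve
$-\Delta u=f\in L^2(\Omega)$. Let $u_\M$ be its Galerkin approximation by
continuous piecewise polynomials of degree $\ell$. We use the standard
indicators $\xi_\M(K):=\xi(u_\M,f;K)$ and oscillation, given by
\[
\xi(v,\tilde f;K)^2:=h_K^2\|\tilde f+\Delta v\|_K^2
+h_K\|\Jump{\nabla v}\cdot n\|_{\partial K\cap\Omega}^2,\qquad
\osc(K):=h_K\|f-\Pi f\|_K.
\]

\begin{theorem}[Instance optimality for Lagrange elements]\label{T:Poisson}
Let $d\ge2$, $\ell\ge1$ and $\theta\in(0,1]$. The loop of
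section~\ref{SS:loop} converges and there are $c,C>0$, independent of $f$,
such that
\[
\|\nabla(u-u_{\M_k})\|+\osc(\M_k)\le C\bigl(\|\nabla(u-u_\M)\|+\osc(\M)\bigr)
\]
for all $k\ge0$ and all $\M\in\MM$ with $\#\M-\#\M_0\le c\,(\#\M_k-\#\M_0)$.
\end{theorem}

\begin{proof}
We repeat the above arguments with scalar functions and $g:=f$. Let
$Z:=H^1_0(\Omega)$, let $V_\M=Z_\M$ be the Lagrange space and let $E$ be the
identity. Then $G=\nabla$, while $N$, $L$ and $J$ vanish. Define $Iv$ by
averaging the values of the projections $\pi_Kv$ at the interior Lagrange
nodes. Nodal averaging satisfies the bound in (E3). Hence $v-Iv$ enjoys the
estimates stated for $v-EIv$ after \eqref{interp}. For $3Q\subseteq\Omega$,
let $\Aff_Q$ consist of all affine functions. Only three proofs need a change.

In Lemma~\ref{L:residual}, take $y_x:=\lambda_xy$ and integrate by parts once.
In Lemma~\ref{L:sources}, $v$ is continuous and \eqref{seminorm} is replaced
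by the supremum of $((\bar g,\psi)+(v,\Delta\psi))/(h_K\|D^2\psi\|)$. If this
vanishes, so do $\bar g+\Delta v$ and $\Jump{\nabla v}\cdot n$. In
Lemma~\ref{L:Cacc}, define $\chi\bar w$ and $\chi^2\bar w$ by multiplying the
nodal values of $\bar w$ by those of $\chi_0$ and $\chi_0^2$. Then \eqref{IMS}
holds with pairs of nodes in place of pairs of simplices, and
$a(\bar w,\chi^2\bar w)=0$, so that no correction $b$ is needed.

Thus \eqref{io} holds, and $\Err(\M)\le\|\nabla(u-u_\M)\|+\osc(\M)$ completes
the proof.
\end{proof}

\end{document}
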